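\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\def\pf{\noindent {\bf Proof: \,}}

\begin{document}

\title[A gap above $c=1$]{A gap above $c=1$ and the classification of rational vertex operator algebras with central charges $c\leq 36/35$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that no strongly rational vertex operator algebra has effective central charge in the interval $(1,36/35]$. In particular, unitary rational conformal field theories have a gap in the central charge above $c=1$, and their chiral algebras with $c\leq 36/35$ are classified. For every $c>1$, the conductor of such a chiral algebra is bounded in terms of $c$ and the number of conformal weights below $(c-1)/24$.
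\end{abstract}
\maketitle

\section{Introduction}

The first question in the classification of unitary rational conformal field theories is which central charges occur. Below $1$ the answer is the discrete series of \cite{FQS}, and the corresponding vertex operator algebras were classified by Dong and Lin \cite{DL}, following \cite{DZ}. The case $c=1$ was studied in \cite{Ki}, \cite{DJ} and other papers, and was recently settled in \cite{GR}, \cite{CGG} and \cite{X}. Above $1$ the Virasoro algebra imposes no restriction. The central charge must be a rational number \cite{AM}, \cite{DLM}, but to our knowledge no rational number $c>1$ has been excluded so far.

On the other hand, no unitary theory with discrete spectrum and $1<c<8/7$ is known. It has been conjectured that there is a ``desert'' $1<c<1+\epsilon$ containing no such theory (see \cite{KPV}), and Hellerman has asked whether one exists with $1<c<1.001$ (see \cite{N}). The closest earlier results are the numerical bounds of \cite{BLLT}, \cite{KPV} and \cite{N}. They constrain the light spectrum of a theory in this range, rational or not, and leave its existence open.

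In this paper we prove the desert conjecture for rational theories. Our first main result (Theorem \ref{gap}) is that the effective central charge $\tilde c$ of any strongly rational vertex operator algebra satisfies
$$\tilde c\leq 1\qquad\text{or}\qquad \tilde c>\frac{36}{35}.$$
We assume neither unitarity nor a bound on the number of irreducible modules. For the chiral algebra of a unitary theory one has $\tilde c=c$. Hence the known lists for $c\leq 1$ are complete up to $c=36/35$ (Theorem \ref{classification}), and Hellerman's question has a negative answer among rational theories. There is a gap of the same width above $c=3/2$ for $N=1$ superconformal theories (Theorem \ref{super}).

Our second main result (Theorem \ref{conductor}) applies at every central charge $c>1$. Suppose that all irreducible modules other than the vacuum have positive conformal weight, and that $K$ distinct conformal weights lie below $(c-1)/24$. Then every prime power dividing the order of the modular $T$-matrix is at most $BK^6$, where $B$ depends only on an upper bound for $c$. So the number of light weights controls the denominators of $c$ and of all conformal weights. In particular, central charges greater than $1$ can accumulate only if $K$ tends to infinity.

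The starting point is an observation of Kiritsis \cite{Ki}. If $c=1$, the product of a character with the Dedekind function $\eta$ is a holomorphic modular form of weight $1/2$, and so it is a combination of theta series by the Serre--Stark theorem \cite{SS}. If $c>1$, this product has a pole of order $(c-1)/24$ and its level is unknown. We show that a modular form of weight $1/2$ on a congruence subgroup cannot have only small poles, whatever the level (Theorem \ref{small}). Cutting off a small pole high in the cusp gives a square integrable function which is almost holomorphic. The theorems of Waldspurger and Kim--Sarnak provide a spectral gap that is uniform in the level, so this function is close to a holomorphic form. That is impossible, because it still has large negative Fourier modes.

Spectral gaps were used in a related way in weight $0$ by Zograf \cite{Zo} and Abramovich \cite{A}, to bound the gonality of modular curves. The transfer of the gap to weight $1/2$ by the Shimura lift is well known \cite{Sa}. For the second main result we also use the largeness of the representations of $SL_2(\Z/N\Z)$, in the spirit of \cite{SX}.

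Section 2 collects the facts that we need on vertex operator algebras and on the spectrum in weight $1/2$. Section 3 contains two theorems on the poles of modular forms. In Section 4 we deduce the main results and indicate what remains open.

\section{Preliminaries}

\subsection{Vertex operator algebras}
A vertex operator algebra $V$ is called {\em strongly rational} if it is simple, self dual, of CFT type, rational and $C_2$-cofinite. Such a $V$ has finitely many irreducible modules $M^i$, $i\in I$, where $M^0=V$. Let $\lambda_i$ be the conformal weight of $M^i$, that is, the lowest eigenvalue of $L(0)$ on it. The central charge $c$ and the $\lambda_i$ are rational \cite{DLM}. The {\em effective central charge} of $V$ is
$$\tilde c=c-24\min_i\lambda_i.$$
The {\em conductor} of $V$ is the least positive integer $n$ such that $n(\lambda_i-c/24)\in\Z$ for all $i$.

We call $V$ {\em positive} if $\lambda_i>0$ for all $i\neq 0$. In this case $\tilde c=c$. If every $M^i$ is a unitary module for the Virasoro algebra, as it is for the chiral algebra of a unitary rational theory, then $V$ is positive. Indeed, $\lambda_i\geq 0$, and a nonzero vector of weight $0$ is killed by $L(-1)$ and therefore generates a copy of $V$ \cite{Li}. According to the preprint \cite{O}, all irreducible modules of a unitary strongly rational vertex operator algebra are unitary, so these algebras are positive. None of our proofs uses \cite{O}.

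\subsection{Modular invariance and the congruence property}
Let $\h$ be the upper half plane. Write $\tau=x+iy\in\h$ and $q^\alpha=e^{2\pi i\alpha\tau}$. Set
$$S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad T=\begin{pmatrix}1&1\\0&1\end{pmatrix},$$
and let $(c_\gamma,d_\gamma)$ denote the bottom row of a matrix $\gamma$. The principal congruence subgroup of level $N$ is $\Gamma(N)$. The characters of $V$ are
$$Z_i(\tau)=\tr_{M^i}q^{L(0)-c/24},$$
and ${\bf Z}$ is the column vector $(Z_i)_{i\in I}$.

\begin{theorem}\label{modular}
Let $V$ be strongly rational.

(1) {\rm\cite{Z}} The $Z_i$ are holomorphic on $\h$, and the trace functions of $V$ define a representation $\rho_V$ of $SL_2(\Z)$ on $\C^I$ with ${\bf Z}(\gamma\tau)=\rho_V(\gamma){\bf Z}(\tau)$. The matrix $\rho_V(T)$ is diagonal with entries $e^{2\pi i(\lambda_i-c/24)}$.

(2) {\rm\cite{H}} The entries $\rho_V(S)_{i0}$ are all nonzero.

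(3) {\rm\cite{DLN}} The kernel of $\rho_V$ contains $\Gamma(N)$ for some $N$.
\end{theorem}

\subsection{Modular forms of weight $1/2$}
Let $\Gamma=PSL_2(\Z)$ and $\Gamma_\infty=\langle T\rangle$. A {\em congruence representation} is a unitary representation $\rho$ of $\Gamma$ on a finite dimensional Hilbert space $(E,(\,,))$ which is trivial on the image of some $\Gamma(N)$. Put
$$\eta(\tau)=q^{1/24}\prod_{n\geq1}(1-q^n),\qquad J(\gamma,\tau)=\frac{\eta(\gamma\tau)}{\eta(\tau)}.$$
Then $|J(\gamma,\tau)|^4=y/\im\gamma\tau$, and $\Gamma$ acts on functions $f:\h\to E$ by
$$(f|\gamma)(\tau)=J(\gamma,\tau)^{-1}\rho(\gamma)^{-1}f(\gamma\tau).$$
We shall use the operator $D=2y\,\partial/\partial\bar\tau$. It satisfies
\begin{equation}\label{Dslash}
D(f|\gamma)=\frac{c_\gamma\tau+d_\gamma}{c_\gamma\bar\tau+d_\gamma}\,(Df)|\gamma,
\end{equation}
where the scalar factor has absolute value $1$.

For $\Gamma$-invariant and for $T$-invariant functions, respectively, set
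$$\langle f_1,f_2\rangle=\int_{\Gamma\backslash\h}(f_1,f_2)\,\frac{dx\,dy}{y^{3/2}},\qquad
\langle f_1,f_2\rangle_\infty=\int_0^\infty\!\!\int_0^1(f_1,f_2)\,\frac{dx\,dy}{y^{3/2}}.$$
By (\ref{Dslash}), the same formulas define $\langle Df_1,Df_2\rangle$ and $\langle Df_1,Df_2\rangle_\infty$. Let $L^2(\rho)$ be the space of $\Gamma$-invariant functions of finite norm, and let $\mathcal M(\rho)$ be the subspace of holomorphic ones. Note that an invariant function which is bounded on the standard fundamental domain lies in $L^2(\rho)$.

If $w$ is $T$-invariant and vanishes for all sufficiently small $y$, then the Poincar\'e series
$$Pw=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}w|\gamma$$
is a locally finite sum and is $\Gamma$-invariant. For invariant $f$, unfolding gives
\begin{equation}\label{unfold}
\langle f,Pw\rangle=\langle f,w\rangle_\infty,\qquad \langle Df,DPw\rangle=\langle Df,Dw\rangle_\infty,
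\end{equation}
each identity being valid when its right side converges absolutely.

A {\em weakly holomorphic form of type $\rho$} is a holomorphic $\Gamma$-invariant function $F:\h\to E$ whose Fourier expansion
$$F(\tau)=\sum_{\alpha\in\Q}a_\alpha q^\alpha$$
has finitely many terms with $\alpha<0$. The numbers $\alpha$ with $a_\alpha\neq0$ are the {\em exponents} of $F$. The elements of $\mathcal M(\rho)$ are exactly the forms without negative exponents. Invariance under $T$ means that
\begin{equation}\label{eigen}
\rho(T)a_\alpha=e^{2\pi i(\alpha-1/24)}a_\alpha.
\end{equation}
Consequently any two $T$-invariant terms $aq^\alpha$, $a'q^{\alpha'}$ satisfy
\begin{equation}\label{orth}
\int_0^1(aq^\alpha,a'q^{\alpha'})\,dx=0\qquad(\alpha\neq\alpha').
\end{equation}
This is clear if $\alpha-\alpha'\in\Z$, and otherwise $(a,a')=0$ by (\ref{eigen}).

\subsection{The spectral gap}
Let $\theta(\tau)=\sum_{n\in\Z}q^{n^2}$. For $4\mid N$, let $\mathcal H_N$ be the space of functions on $\h$ which transform under $\Gamma(N)$ in the same way as $y^{1/4}\theta$ and are square integrable on $\Gamma(N)\backslash\h$. The Laplacian of weight $1/2$,
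$$\Delta=-y^2(\partial_x^2+\partial_y^2)+\tfrac i2\,y\,\partial_x,$$
defines a self-adjoint operator on $\mathcal H_N$. Throughout the paper we put
$$\mu=\frac{7}{128},\qquad \kappa=\frac1{16}-\mu^2=\frac{975}{16384}.$$

\begin{theorem}[\cite{W1}, \cite{W2}, \cite{KS}]\label{spectrum}
For every $N$ divisible by $4$, the spectrum of $\Delta$ on $\mathcal H_N$ is contained in $\{3/16\}\cup[1/4-\mu^2,\infty)$.
\end{theorem}

We recall how this follows from the cited results; compare \cite{Sa}. The continuous spectrum lies in $[1/4,\infty)$ \cite{R}. An eigenvalue $1/4-\nu^2$ with $\nu>0$ belongs to a vector of weight $1/2$ in an irreducible constituent of the genuine discrete spectrum of the metaplectic cover of $SL_2$ over $\Q$. By Waldspurger's theorem (\cite{W1}, \cite{W2}; see also \cite{GI}) there are two kinds of constituents. Those of the first kind are generated by unary theta series. Their vectors of weight $1/2$ are holomorphic and have eigenvalue $3/16$. A constituent of the second kind has a cuspidal Shimura lift to $PGL_2$, whose Laplace eigenvalue is $1/4-(2\nu)^2$. The bound of Kim and Sarnak \cite{KS} then gives $2\nu\leq 7/64$.

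\begin{proposition}\label{poincare}
Let $\rho$ be a congruence representation. Suppose that $f\in L^2(\rho)$ is locally Lipschitz with $\|Df\|<\infty$, and that $f_1\in L^2(\rho)$ is orthogonal to $\mathcal M(\rho)$. Then
$$\kappa\,|\langle f,f_1\rangle|^2\leq\|Df\|^2\,\|f_1\|^2.$$
\end{proposition}
\pf The eta quotient $\theta/\eta$ is a modular function for a congruence subgroup. Choose $N$ divisible by $4$ such that $\Gamma(N)$ fixes $\theta/\eta$ and acts trivially on $E$. Then $f\mapsto y^{1/4}f$ identifies $L^2(\rho)$, up to a constant factor in the norm, with the fixed subspace of $E\otimes\mathcal H_N$ under a unitary action of a finite quotient of $\Gamma$. This action commutes with $\Delta$.

Integration by parts shows that $\|Df\|^2$ is the quadratic form of $\Delta-3/16$ on smooth functions with compact support modulo $\Gamma$. Since the hyperbolic metric is complete, cutting off and smoothing extends this to every $f\in L^2(\rho)$ with $\|Df\|<\infty$. Thus the kernel of $\Delta-3/16$ is $\mathcal M(\rho)$. If $\Pi$ is the orthogonal projection onto it, Theorem \ref{spectrum} gives
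$$\|Df\|^2\geq\kappa\|f-\Pi f\|^2.$$
Now apply the Cauchy--Schwarz inequality to $\langle f,f_1\rangle=\langle f-\Pi f,f_1\rangle$.
\qed

\section{Poles of modular forms of weight $1/2$}

In this section we apply Proposition \ref{poincare} to a truncation of a weakly holomorphic form.

\subsection{Construction of a cutoff function}
Put $t_0=3/200$. The following lemma is the only numerical part of the argument.

\begin{lemma}\label{cutoff}
There is a smooth real function $g$ on $[t_0,\infty)$ such that $g(t_0)=1$, both $g$ and $g'$ are $O(e^{-t})$, and the integrals
$$I_0=\int_{t_0}^\infty g(t)^2e^tt^{-3/2}dt,\qquad I_1=\int_{t_0}^\infty g'(t)^2e^tt^{1/2}dt$$
satisfy $I_1<\kappa I_0$.
\end{lemma}
\pf In this proof $\Gamma$ is the gamma function, $\psi=\Gamma'/\Gamma$, and $M$, $U$ are the confluent hypergeometric functions. Put $r_\pm=1/4\pm\mu$, so that $r_-=25/128$, $r_+=39/128$ and $r_+r_-=\kappa$. Substitution of power series shows that the equation
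\begin{equation}\label{ode}
(e^tt^{1/2}G')'+\kappa\, e^tt^{-3/2}G=0
\end{equation}
has the solutions $G_\pm(t)=t^{r_\pm}M(r_\pm,1\pm2\mu,-t)$. Set
$$G=G_--R\,G_+,\qquad R=\frac{\Gamma(1-2\mu)\,\Gamma(3/4+\mu)}{\Gamma(1+2\mu)\,\Gamma(3/4-\mu)}.$$
Kummer's transformation and the connection formula \cite[13.2.39, 13.2.42]{DLMF} give
$$G(t)=\frac{\Gamma(3/4+\mu)}{\Gamma(2\mu)}\,e^{-t}\,t^{r_+}\,U(3/4+\mu,1+2\mu,t).$$
Hence $G>0$, and $G$ and $G'$ are $O(e^{-t}t^{-1/2})$ at infinity. Take $g=G/G(t_0)$. Integration by parts and (\ref{ode}) yield
$$I_1-\kappa I_0=-e^{t_0}t_0^{1/2}g'(t_0).$$
It remains to prove that $G'(t_0)>0$.

Termwise differentiation gives
\begin{equation}\label{derivative}
128\,t^{1-r_-}G'(t)=25\,M\big(\tfrac{153}{128},\tfrac{114}{128},-t\big)-39\,R\,t^{7/64}M\big(\tfrac{167}{128},\tfrac{142}{128},-t\big).
\end{equation}
At $t=t_0$ both series alternate and have decreasing terms. So
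\begin{align*}
M\big(\tfrac{153}{128},\tfrac{114}{128},-t_0\big)&\geq1-\tfrac{153}{114}t_0>0.9798,\\
M\big(\tfrac{167}{128},\tfrac{142}{128},-t_0\big)&\leq1-\tfrac{167}{142}t_0+\tfrac{167\cdot295}{2\cdot142\cdot270}t_0^2<0.9826.
\end{align*}
Also $t_0^{7/64}<0.632$. To bound $R$, put $z=2\mu=7/64$ and let $\gamma_0$ be Euler's constant. The concavity of $\psi$ and the Taylor series of $\log\Gamma$ give
$$\log\frac{\Gamma(3/4+\mu)}{\Gamma(3/4-\mu)}\leq z\,\psi(3/4),\qquad
\log\frac{\Gamma(1-z)}{\Gamma(1+z)}=2\gamma_0z+2\!\!\sum_{k=3,5,\dots}\!\!\frac{\zeta(k)z^k}{k}.$$
Since $2\gamma_0+\psi(3/4)=\gamma_0+\pi/2-3\log2<0.069$, we obtain
$$\log R<0.069\,z+\frac{2\zeta(3)z^3}{3(1-z^2)}<0.009,$$
and $R<1.01$. Therefore the right side of (\ref{derivative}) at $t_0$ exceeds
$$25\cdot0.9798-39\cdot1.01\cdot0.632\cdot0.9826>24.49-24.47>0.$$
This proves the lemma.
\qed

\vskip0.25cm
The existence of some admissible $t_0>0$ needs no computation. For $g(t)=e^{t_0-t}$ and $t_0\to0$, the integral $I_1$ stays bounded while $I_0\to\infty$. The special functions serve only to give a good constant.

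From now on $g$ is the function of Lemma \ref{cutoff}, extended by $g(t)=1$ for $0<t\leq t_0$. The extension is Lipschitz.

\subsection{Truncation of the principal part}\label{truncation}
Let $\rho$ be a congruence representation and let $F=\sum a_\alpha q^\alpha$ be a weakly holomorphic form of type $\rho$. Assume that the set $A$ of its negative exponents is nonempty and is contained in $[-\delta,0)$. Put
$$\beta_\alpha=4\pi|\alpha|,\qquad Y=\frac{4\pi\delta}{t_0},\qquad W=\sum_{\alpha\in A}\beta_\alpha^{1/2}|a_\alpha|^2>0.$$
For a real function $\phi$ on $(0,\infty)$ define the $T$-invariant function
$$[\phi](\tau)=\sum_{\alpha\in A}\phi(\beta_\alpha y)\,a_\alpha q^\alpha.$$
We have $|q^\alpha|^2=e^{\beta_\alpha y}$ for $\alpha\in A$. So (\ref{orth}) and the substitution $t=\beta_\alpha y$ give
\begin{equation}\label{diagonal}
\langle[\phi_1],[\phi_2]\rangle_\infty=W\int_0^\infty\phi_1(t)\phi_2(t)\,e^tt^{-3/2}dt.
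\end{equation}
Let $\chi$ be the characteristic function of $(t_0,\infty)$, and set
$$u=[1-g],\qquad w=[\chi g].$$
Then $Du=-i[tg']$ almost everywhere. The functions $u$, $w$ and $Du$ vanish for $y\leq 1/Y$. Moreover $w$ and $Du$ decay exponentially as $y\to\infty$, and $F-u$ remains bounded. Define
\begin{gather*}
R_1={\sum_\gamma}'\langle u|\gamma,w\rangle_\infty,\qquad R_2={\sum_\gamma}'\langle w|\gamma,w\rangle_\infty,\\
R_3={\sum_\gamma}'\langle D(u|\gamma),Du\rangle_\infty,
\end{gather*}
where the sums run over the cosets $\gamma\in\Gamma_\infty\backslash\Gamma$ with $c_\gamma\neq0$. For such $\gamma$ one has $y\cdot\im\gamma\tau\leq c_\gamma^{-2}$. Hence a pair $(\gamma,\tau)$ contributes to one of the $R_j$ only if
\begin{equation}\label{range}
0<|c_\gamma|<Y,\qquad 1/Y<y<Y,\qquad 1/Y<\im\gamma\tau<Y.
\end{equation}
These conditions imply $|c_\gamma\tau+d_\gamma|<Y$. As $0\leq x\leq1$, the number of cosets which contribute is bounded in terms of $Y$.

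\begin{proposition}\label{key}
There is an absolute constant $\epsilon_0>0$ such that
$$\max(|R_1|,|R_2|,|R_3|)\geq\epsilon_0W$$
for all $\rho$ and $F$ as above.
\end{proposition}
\pf Put $f=F-Pu$ and $f_1=Pw$. Both are invariant and locally bounded, and $f$ is locally Lipschitz. For $y>Y$ we have $f=F-u$ and $f_1=w$. It follows that $f$, $f_1$ and $Df$ have finite norm. The elements of $\mathcal M(\rho)$ have no negative exponents, so $f_1$ is orthogonal to $\mathcal M(\rho)$ by (\ref{unfold}) and (\ref{orth}).

The part of $F-u$ with negative exponents is $[g]$, and $Df=-DPu$. Separating the identity coset in (\ref{unfold}) and using (\ref{orth}) and (\ref{diagonal}), we find
\begin{align*}
\langle f,f_1\rangle&=\langle F-u,w\rangle_\infty-R_1=I_0W-R_1,\\
\|f_1\|^2&=\langle w,w\rangle_\infty+R_2=I_0W+R_2,\\
\|Df\|^2&=\langle Du,Du\rangle_\infty+R_3=I_1W+R_3.
\end{align*}
Since $I_1<\kappa I_0$, we can fix $0<\epsilon_0<I_0$ with
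$$(I_1+\epsilon_0)(I_0+\epsilon_0)<\kappa(I_0-\epsilon_0)^2.$$
If all three $|R_j|$ were smaller than $\epsilon_0W$, we would get $\|Df\|^2\|f_1\|^2<\kappa|\langle f,f_1\rangle|^2$, contrary to Proposition \ref{poincare}.
\qed

\subsection{Modular forms with small poles}

\begin{theorem}\label{small}
Let $\rho$ be a congruence representation and let $F$ be a weakly holomorphic form of type $\rho$. If all exponents of $F$ are at least $-1/840$, then $F$ has no negative exponents.
\end{theorem}
\pf Otherwise Subsection \ref{truncation} applies with $\delta=1/840$. Then $Y=20\pi/63<1$, so no $\gamma$ satisfies (\ref{range}). Thus $R_1=R_2=R_3=0$, which contradicts Proposition \ref{key}.
\qed

\vskip0.25cm
We shall use a scalar version. Let $h\neq0$ be a modular function for a subgroup of finite index in $SL_2(\Z)$, holomorphic on $\h$ and meromorphic at the cusps. Define $c(h)$ by the condition that $-c(h)/24$ is the smallest exponent of $q$ occurring in any of the functions $h(\gamma\tau)$, $\gamma\in SL_2(\Z)$.

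\begin{corollary}\label{scalar}
If $h$ is invariant under a congruence subgroup, then $c(h)\leq1$ or $c(h)>36/35$.
\end{corollary}
\pf Let $h$ be invariant under $\Gamma(N)$, and let $\Gamma'$ be the image of $\Gamma(N)$ in $\Gamma$. The vector $X(\tau)=(h(\gamma\tau))_{\gamma\in\Gamma'\backslash\Gamma}$ transforms by a permutation representation $\rho$ which is trivial on $\Gamma'$. So $\eta X$ is a weakly holomorphic form of type $\rho$. Its smallest exponent is $-(c(h)-1)/24$, and Theorem \ref{small} applies because $840=24\cdot35$.
\qed

\subsection{Modular forms with few negative exponents}
For larger poles the sums $R_j$ need not vanish. We now show that they are small when the order of $\rho(T)$ is large compared with the number of negative exponents.

\begin{lemma}\label{coefficient}
Let $\rho$ be an irreducible congruence representation, and let $Q$ be a prime power dividing the order of $\rho(T)$. If $a$, $b$ are unit eigenvectors of $\rho(T)$ and $c_\gamma\neq0$, then
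$$|(\rho(\gamma)a,b)|\leq2\,(c_\gamma^4/Q)^{1/6}.$$
\end{lemma}
\pf By the Chinese remainder theorem, $\rho$ is a finite tensor product of irreducible representations $\rho_p$ of the groups $SL_2(\Z_p)$. The eigenvalues of $\rho_p(T)$ have $p$-power order. Hence each spectral projection of $\rho(T)$ is a tensor product of spectral projections of the $\rho_p(T)$. For two such projections $\Pi$, $\Pi'$ we have
$$\|\Pi'\rho(\gamma)\Pi\|=\prod_p\|\Pi'_p\,\rho_p(\gamma)\,\Pi_p\|,$$
and each factor is at most $1$. So it suffices to prove the inequality for $\sigma=\rho_p$, where $p\mid Q$. Enlarging $Q$, we may assume that it is the order of $\sigma(T)$.

The operator $\sigma(T)$ has an eigenvalue $\xi$ of order $Q$. Conjugation by diagonal matrices shows that $\xi^{l^2}$ is also an eigenvalue for every $l$ prime to $p$. The group $(\Z/Q\Z)^\times$ contains at least $Q/8$ squares, so
\begin{equation}\label{dimension}
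\dim\sigma\geq Q/8.
\end{equation}

For $s\in\Z_p$ put $n(s)=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ and $k_s=\gamma^{-1}n(s)\gamma$. We give $\Z_p$ its Haar probability measure. The function $\Phi(k)=|(\sigma(k)a,a)|$ is invariant on both sides under all $n(s)$. Write $\sigma(n(s))b=\omega(s)b$, where $\omega$ is a character of $\Z_p$. The orthogonal projection onto the eigenspace containing $b$ is $\int\overline{\omega(s)}\sigma(n(s))\,ds$. Applying it to $\sigma(\gamma)a$, we obtain
\begin{equation}\label{average}
|(\sigma(\gamma)a,b)|^2\leq\int_{\Z_p}\Phi(k_s)\,ds.
\end{equation}

The lower left entry of $k_s$ is $-c_\gamma^2s$. On the set of matrices $k\in SL_2(\Z_p)$ with $k_{21}\neq0$, the entries $k_{11},k_{21},k_{22}$ are coordinates, and the Haar probability measure is
$$(1-p^{-2})^{-1}|k_{21}|_p^{-1}\,dk_{11}\,dk_{21}\,dk_{22}.$$
Passing from $k$ to $n(s_1)kn(s_2)$ fixes $k_{21}$, adds $s_1k_{21}$ to $k_{11}$, and adds $s_2k_{21}$ to $k_{22}$. Thus the map $(s_1,s,s_2)\mapsto n(s_1)k_sn(s_2)$ is injective for $s\neq0$, and it pulls the Haar measure back to
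$$(1-p^{-2})^{-1}|c_\gamma|_p^4\,|s|_p\,ds_1\,ds\,ds_2.$$
By Schur orthogonality the integral of $\Phi^2$ over $SL_2(\Z_p)$ is $1/\dim\sigma$. Together with $|c_\gamma|_p\geq|c_\gamma|^{-1}$ and (\ref{dimension}), this gives
$$\int_{\Z_p}\Phi(k_s)^2|s|_p\,ds\leq\frac{8c_\gamma^4}{Q}=r^3,\qquad\text{where } r=2(c_\gamma^4/Q)^{1/3}.$$
The set $|s|_p\leq r$ has measure at most $r$ and $\Phi\leq1$, so this set contributes at most $r$ to the integral in (\ref{average}). By the Cauchy--Schwarz inequality its complement contributes at most $(r^3/r)^{1/2}=r$. Therefore $|(\sigma(\gamma)a,b)|^2\leq2r$, as claimed.
\qed

\begin{theorem}\label{few}
For every $\delta>0$ there is a constant $B(\delta)$ with the following property. Let $\rho$ be an irreducible congruence representation. Suppose that some weakly holomorphic form of type $\rho$ has exactly $k\geq1$ negative exponents, all at least $-\delta$. Then every prime power dividing the order of $\rho(T)$ is at most $B(\delta)k^6$.
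\end{theorem}
\pf We use the notation of Subsection \ref{truncation}. Let $Q$ be such a prime power. The constants $B_1$, $B_2$ below depend only on $\delta$.

Each of $u$, $w$, $Du$ has the form $\sum_{\alpha\in A}\phi_\alpha(\tau)a_\alpha$ with scalar functions $\phi_\alpha$. Consider the region $y<Y$. There $\beta_\alpha y\leq t_0Y^2$, so the $\phi_\alpha$ are bounded in terms of $\delta$. Furthermore $\phi_\alpha$ vanishes in this region unless $\alpha$ belongs to
$$A'=\{\alpha\in A\mid\beta_\alpha>t_0/Y\}.$$
By (\ref{range}), both $\tau$ and $\gamma\tau$ lie in this region whenever they contribute to $R_j$. The number of contributing cosets, the factor $|J(\gamma,\tau)|^{-1}$ and the measure of the domain of integration are also bounded in terms of $\delta$. We use (\ref{Dslash}) and (\ref{eigen}), and apply Lemma \ref{coefficient} to $\gamma^{-1}$, whose lower left entry is $-c_\gamma$. This gives
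$$|R_j|\leq B_1\,Q^{-1/6}\Big(\sum_{\alpha\in A'}|a_\alpha|\Big)^2\leq B_1\,Q^{-1/6}\,k\sum_{\alpha\in A'}|a_\alpha|^2\leq B_2\,Q^{-1/6}\,k\,W$$
for $j=1,2,3$. Proposition \ref{key} now shows that $Q\leq(B_2k/\epsilon_0)^6$.
\qed

\section{Central charges of rational vertex operator algebras}

\subsection{The gap above $c=1$}
Here is the first main result.

\begin{theorem}\label{gap}
Let $V$ be a strongly rational vertex operator algebra. Then $\tilde c\leq1$ or $\tilde c>36/35$. In particular, there is no positive strongly rational vertex operator algebra with $1<c\leq36/35$.
\end{theorem}
\pf Choose $i$ with $\lambda_i$ minimal and put $h=Z_i$. The leading exponent of $h$ is $-\tilde c/24$. By Theorem \ref{modular}(1), each $h(\gamma\tau)$ is a linear combination of the $Z_j$, so it contains no smaller exponent. Thus $c(h)=\tilde c$. By Theorem \ref{modular}(3), $h$ is invariant under a congruence subgroup, and Corollary \ref{scalar} applies.
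\qed

\vskip0.25cm
For coprime $p,p'\geq2$ put $c_{p,p'}=1-6(p-p')^2/pp'$. The Virasoro vertex operator algebra $L(c_{p,p'},0)$ is strongly rational. It has a unique irreducible module of minimal weight, and its effective central charge is $1-6/pp'$.

\begin{remark}{\rm
(1) The algebra $L(c_{2,5},0)\otimes L(c_{2,9},0)$ has $\tilde c=16/15$. So the true width of the gap for $\tilde c$ is between $1/35$ and $1/15$.

(2) Without positivity one cannot replace $\tilde c$ by $c$, since $L(c_{4,5},0)\otimes L(c_{5,7},0)$ has $c=71/70$.

(3) The congruence property is essential. Let
$$\ff(\tau)=q^{-1/48}\prod_{n\geq1}(1+q^{n-1/2})$$
be Weber's function. It has no zeros on $\h$, and for each $m\geq1$ the function $h=\ff^{\,2+1/m}$ is invariant under a subgroup of finite index. It has $c(h)=1+1/(2m)$.}
\end{remark}

\subsection{Classification of positive vertex operator algebras with $c\leq 36/35$}
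Following the notation of \cite{DL}, put
$$c_m=1-\frac6{(m+2)(m+3)},\qquad h^m_{r,s}=\frac{(r(m+3)-s(m+2))^2-1}{4(m+2)(m+3)}.$$
Theorem \ref{gap} combines with the known classifications for $c<1$ and $c=1$ as follows.

\begin{theorem}\label{classification}
Let $V$ be a positive strongly rational vertex operator algebra with $c\leq36/35$. Then $V$ is isomorphic to one of the following:

(1) $L(c_m,0)$ with $m\geq0$;

(2) $L(c_m,0)\oplus L(c_m,h^m_{1,m+2})$ with $m>0$ and $m\equiv0,3\pmod4$;

(3) one of the four exceptional extensions of $L(c_m,0)$, $m=9,10,27,28$, constructed in \cite{DL};

(4) $V_L$ or $V_L^+$, where $L$ is a positive definite even lattice of rank one;

(5) $L_{sl_2}(1,0)^G$, where $G$ is $A_4$, $S_4$ or $A_5$.
\end{theorem}
\pf By Theorem \ref{gap} we have $c\leq1$. If $c=1$, then \cite[Theorem 3.1]{GR} states that $V$ occurs in (4) or (5); see also \cite{CGG}, \cite{X}.

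Let $c<1$. Since $c=\tilde c$, it is shown in \cite{DZ} that $V$ is either $\C=L(c_0,0)$ or an extension of some $L(c_{p,p'},0)$. In the second case the character of $V$ dominates that of $L(c_{p,p'},0)$. By Theorem \ref{modular}(1) and (2), the values of these characters at $\tau=it$, $t\to0^+$, are asymptotic to nonzero multiples of $e^{\pi c/(12t)}$ and $e^{\pi(1-6/pp')/(12t)}$. Hence $c_{p,p'}\geq1-6/pp'$, which forces $|p-p'|=1$. So $V$ is a unitary module for the Virasoro algebra. The simple self dual vertex operator algebras of CFT type with this property and with $c<1$ are those in (1)--(3) \cite{DL}.
\qed

\subsection{The gap above $c=3/2$ for $N=1$ superalgebras}
Let $V=V_{\bar0}\oplus V_{\bar1}$ be a simple vertex operator superalgebra of CFT type, where $V_{\bar0}$ has weights in $\Z$ and $V_{\bar1}$ has weights in $\frac12+\Z$. Assume that $V$ has an $N=1$ superconformal vector. The Neveu--Schwarz algebra then acts on all $V$-modules. The Ramond algebra acts on all modules twisted by the parity automorphism, which we call Ramond modules.

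\begin{theorem}\label{super}
Assume that $V_{\bar0}$ is strongly rational, and that the irreducible $V$-modules and the irreducible Ramond modules are unitary for the respective superconformal algebras. Then $c\leq3/2$ or $c>3/2+1/35$.
\end{theorem}
\pf Suppose that $c>3/2$. The character $\ch_V=\tr_Vq^{L(0)-c/24}$ is a sum of characters of $V_{\bar0}$, and $\ff$ is a modular function for a congruence subgroup. Hence so is $h=\ch_V/\ff$, and $h$ is holomorphic on $\h$.

The subgroup $\Gamma_\theta=\langle S,T^2\rangle$ of $SL_2(\Z)$ has the three cosets $\Gamma_\theta$, $\Gamma_\theta T$ and $\Gamma_\theta TS$. We use the modular invariance theorem for superalgebras \cite{DZh}, \cite{DNR}. It says that for $\gamma$ in these cosets $\ch_V(\gamma\tau)$ is a linear combination of, respectively, characters of irreducible $V$-modules, their supercharacters, and characters of irreducible Ramond modules. In the same three cases $\ff(\gamma\tau)$ is a nonzero multiple of
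$$\ff(\tau),\qquad q^{-1/48}\prod_{n\geq1}(1-q^{n-1/2}),\qquad q^{1/24}\prod_{n\geq1}(1+q^n).$$
In the first two cases $L(0)\geq0$, so all exponents of $h(\gamma\tau)$ are at least $-(c-1/2)/24$. This value occurs for $\gamma=1$. In the third case $L(0)-c/24$ is the square of the Hermitian zero mode of the supercurrent, so all exponents are at least $-1/24$. Therefore $c(h)=c-1/2>1$, and Corollary \ref{scalar} gives $c-1/2>36/35$.
\qed

\subsection{Light conformal weights and the conductor}
We return to vertex operator algebras and allow any central charge $c>1$. Let $K(V)$ be the number of distinct values $\lambda_i$ with $\lambda_i<(c-1)/24$. The vacuum is counted, so $K(V)\geq1$. The second main result is the following.

\begin{theorem}\label{conductor}
For every $C>1$ there is a constant $B_C$ with the following property. If $V$ is a positive strongly rational vertex operator algebra with $1<c\leq C$, then every prime power dividing the conductor of $V$ is at most $B_C\,K(V)^6$.
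\end{theorem}
\pf The representation $\rho_V$ has finite image, so it is unitary for some inner product. Decompose $\C^I=\bigoplus_jE_j$ into irreducible subrepresentations, and let $\pi_j$ be the projection onto $E_j$. Since $V$ is positive, the leading term of $\eta{\bf Z}$ is $e_0q^{-(c-1)/24}$, where $e_0$ is the basis vector of the vacuum. Every negative exponent of $\eta{\bf Z}$ has the form $\lambda_i+l-(c-1)/24$, with $\lambda_i<(c-1)/24$ and an integer $0\leq l<C/24$. So there are at most $(1+C/24)K(V)$ negative exponents, and all of them are at least $-C/24$.

Consider an index $j$ with $\pi_je_0\neq0$. Then $\pi_j{\bf Z}\neq0$, and its values are fixed by $\rho_V(-1)$. Hence $-1$ acts trivially on $E_j$, and $E_j$ is an irreducible congruence representation of $\Gamma$. The form $\eta\,\pi_j{\bf Z}$ has a negative exponent because $c>1$. By Theorem \ref{few}, every prime power dividing the order $n_j$ of $T$ on $E_j$ is at most $B_CK(V)^6$, where $B_C=B(C/24)(1+C/24)^6$.

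Let $E'$ be the sum of these $E_j$, and let $n$ be the least common multiple of these $n_j$. The prime powers dividing $n$ satisfy the same bound. The subrepresentation $E'$ contains $e_0$, so it contains $\rho_V(S)e_0$. Thus the diagonal matrix $\rho_V(T)^n$ fixes $\rho_V(S)e_0$. All entries of this vector are nonzero by Theorem \ref{modular}(2). It follows that $\rho_V(T)^n=1$, that is, the conductor divides $n$.
\qed

\begin{corollary}\label{finite}
Fix $C$ and $K$. The positive strongly rational vertex operator algebras with $1<c\leq C$ and $K(V)\leq K$ have only finitely many central charges and conductors. The characters of all their irreducible modules together span a finite dimensional space.
\end{corollary}
\pf By Theorem \ref{conductor} all the conductors divide one integer $n$. In particular $c\in(24/n)\Z$. The level of $\rho_V$ equals the conductor \cite{DLN}. So the characters are modular functions for $\Gamma(n)$, holomorphic on $\h$, with poles of bounded order at the cusps.
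\qed

\vskip0.25cm
Theorem \ref{conductor} fails at $c=1$, where the lattice algebras have $K(V)=0$ and unbounded conductor. A bound by a power of $K(V)$ is the best kind that can hold. Indeed, for a prime $p>3$ the algebra $L(1/2,0)\otimes V_{\sqrt{2p}\,\Z}$ has $c=3/2$, its conductor is divisible by $p$, and $K(V)\sim\sqrt{p/12}$. So the exponent $6$ cannot be replaced by a number smaller than $2$.

\begin{remark}{\rm
Two parts of the problem are not settled here. We do not know whether a positive strongly rational vertex operator algebra exists with $36/35<c<8/7$. The example with $\tilde c=16/15$ shows that Corollary \ref{scalar} cannot be extended to this whole interval, so a further use of positivity would be needed. Our method also says nothing about irrational theories, since it depends on the congruence property.}
\end{remark}

\end{document}
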